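\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fp}{\overline{\mathbb{F}}_p}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\pp}{\mathfrak{p}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{question}{Question}[section]

\begin{document}

\title[Simple groups of volume preserving diffeomorphisms]{Finitely generated simple groups of volume preserving diffeomorphisms}
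\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct infinite finitely generated simple groups of smooth diffeomorphisms preserving a given volume form or symplectic form on any closed connected manifold of dimension at least two. We also find a finitely presented group without non-trivial finite quotients that acts non-trivially on a closed manifold by real analytic volume preserving diffeomorphisms.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and results}

Let $M$ be a closed connected manifold of dimension $n\geq 2$, let $\omega$ be a volume form or a symplectic form on $M$, and let $\Diff(M,\omega)$ be the group of $C^\infty$-diffeomorphisms preserving $\omega$. We write
\[
G(M)=[\Diff_0(M,\omega),\Diff_0(M,\omega)]
\]
for the commutator subgroup of its identity component. In the symplectic case, $G(M)$ is the group of {\it Hamiltonian diffeomorphisms}.

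A recurring theme of the Zimmer program is the comparison between finitely generated subgroups of $\Diff(M,\omega)$ and linear groups (see \cite{Fis11} for a survey). By a theorem of Malcev, finitely generated linear groups are residually finite (\cite{Mal40}). An infinite finitely generated simple group is therefore as far from being linear as possible. If no invariant form is required, such groups do act smoothly: Ghys and Sergiescu embedded Thompson's group $T$ into the group of $C^\infty$-diffeomorphisms of the circle (\cite{GS87}). However, this action compresses open sets, which an invariant volume forbids. Some non-linear groups do preserve a volume, for instance $\operatorname{Aut}(F_m)$ acting on $\operatorname{SU}(2)^m$ for $m\geq 3$ (see \cite{FP92} for the non-linearity), but this group still maps onto $\GL_m(\Z)$. In the other direction, Fisher and Silberman ruled out volume preserving actions for groups that have no non-trivial finite quotient and in addition satisfy a strong fixed point property (\cite{FS08}).

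This leaves the problem of whether every infinite finitely generated subgroup of $\Diff(M,\omega)$ has a linear representation with infinite image, and in particular whether such a subgroup can be simple. To our knowledge, no example without non-trivial finite quotients was known on any manifold. We solve the problem for every pair $(M,\omega)$:

\begin{theorem}\label{main}
Every finitely generated subgroup of $G(M)$ is contained in a finitely generated simple subgroup of $G(M)$ that is dense in $G(M)$ for the topology of uniform convergence.
\end{theorem}

\begin{corollary}\label{cor}
The group $\Diff(M,\omega)$ contains an infinite finitely generated simple group. All finite dimensional representations of this group, over any field, are trivial.
\end{corollary}

This applies in particular to area preserving diffeomorphisms of all closed oriented surfaces. The only deep ingredient of the proof is the simplicity of $G(M)$, due to Thurston and Banyaga. We combine it with the commutator argument of Higman and Epstein (\cite{Hig54}, \cite{Eps70}), in which density takes the place of compression. Our generators come from permuting small balls. This is reminiscent of Matui's finitely generated simple groups of measure preserving homeomorphisms of the Cantor set (\cite{Mat06}). Density is obtained from polynomial vector fields, as in the work of Anders\'en (\cite{And90}).

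The proof of Theorem \ref{main} depends on diffeomorphisms with small support, so it gives nothing in the real analytic category. There we use an arithmetic argument instead, which has the further advantage of needing only finitely many relations. Products of spheres are equipped with the product of the round volume forms.

\begin{theorem}\label{analytic}\leavevmode
\begin{enumerate}
\item There is an infinite finitely generated group of real analytic volume preserving diffeomorphisms of $(S^2)^4$ that has no non-trivial finite quotient.
\item There is a finitely presented group without non-trivial finite quotients that acts on $(S^2)^3\times(S^3)^2$ by real analytic volume preserving diffeomorphisms, with infinite image.
\end{enumerate}
\end{theorem}

Again, these groups have no non-trivial linear representations. By contrast, finitely generated groups of automorphisms of an algebraic variety are residually finite, as Bass and Lubotzky showed by reducing modulo $p$ (\cite{BL83}). We run this mechanism backwards: a finite quotient would produce a finite orbit in characteristic $p$ that avoids a certain hypersurface, and we show that there is no such orbit. The idea of obstructing finite quotients by means of a module goes back to P.~Hall (\cite{Hal59}).

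We do not prove that the groups in Theorem \ref{analytic} are simple, nor that the action in part (2) is faithful. So the following is left open:

\begin{question}
Can an infinite finitely generated simple subgroup of $\Diff(M,\omega)$ be finitely presented? Can it consist of real analytic diffeomorphisms?
\end{question}

\section{Preliminaries}

We fix a Riemannian metric on $M$ and equip $G(M)$ with the topology of uniform convergence, for which it is a topological group. Closures are always taken inside $G(M)$. Our convention for commutators is $[f,g]=fgf^{-1}g^{-1}$.

\subsection{Exact vector fields}
By a {\it potential} we mean a function if $\omega$ is a symplectic form, and an $(n-2)$-form if $\omega$ is a volume form. A potential $\alpha$ determines a vector field $X_\alpha$ by $\iota_{X_\alpha}\omega=d\alpha$. Such vector fields are called {\it exact}. They preserve $\omega$ and form a Lie algebra.

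For an open set $U\subset M$, let $G(U)$ be the group of time-one maps of time dependent vector fields $X_{\alpha_t}$, where $(\alpha_t)_{t\in[0,1]}$ is a smooth family of potentials supported in a compact subset of $U$. For $U=M$ this is the kernel of the flux homomorphism, and the notation agrees with that of the introduction by the following theorem. We refer to \cite{Ban78} and \cite[Chapter 4]{Ban97} for the symplectic case and to \cite[Chapter 5]{Ban97} for the volume preserving case.

\begin{theorem}[Thurston; Banyaga]\label{TB}\leavevmode
\begin{enumerate}
\item The group $G(M)$ is simple and is the commutator subgroup of $\Diff_0(M,\omega)$.
\item For every open cover $\U$ of $M$, the subgroups $G(U)$, $U\in\U$, generate $G(M)$.
\end{enumerate}
\end{theorem}

A {\it standard ball} is an open set $V\subset M$ that is identified with a round ball in $\R^n$ by a chart, defined on a neighborhood of $\overline V$, in which
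\[
\omega=dx_1\wedge\dots\wedge dx_n\quad\text{or}\quad\omega=dx_1\wedge dx_2+\dots+dx_{n-1}\wedge dx_n.
\]
The standard balls form a basis of the topology of $M$.

\begin{lemma}\label{move}
Let $V$ be a standard ball, $x,x'\in V$, and let $Z\subset V$ be a finite set disjoint from the segment $[x,x']$. Then some element of $G(V)$ is the translation by $x'-x$ near $x$ and the identity near $Z$. In particular, $G(V)$ acts transitively on $V$.
\end{lemma}

\begin{proof}
The constant vector field $x'-x$ has a potential $\alpha$ on $V$. Let $\chi$ be a smooth function with compact support in $V\setminus Z$ that equals $1$ near the segment. The time-one map of $X_{\chi\alpha}$ has the required properties.
\end{proof}

\subsection{Displacement}
A diffeomorphism $g$ {\it displaces} a set $K$ if $g(K)\cap K=\emptyset$. We recall the argument of Higman and Epstein:

\begin{lemma}\label{displace}
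Let $f,f'\in G(M)$ be supported in a set $K$, and let $N\subset G(M)$ be a subgroup normalized by $f$ and $f'$. If some $g\in N$ displaces $K$, then $[f,f']\in N$.
\end{lemma}

\begin{proof}
The element $[f,g]=f\cdot gf^{-1}g^{-1}$ belongs to $N$, and hence so does $[[f,g],f']$. Since $gf^{-1}g^{-1}$ is supported in $g(K)$, it commutes with $f'$. Therefore $[[f,g],f']=[f,f']$.
\end{proof}

\subsection{Flows and polynomial vector fields}
Denote by $\varphi_X^t$ the flow of a vector field $X$.

\begin{lemma}\label{liealg}
Let $L\subset G(M)$ be a closed subgroup. The exact vector fields whose flows are contained in $L$ form a Lie algebra.
\end{lemma}

\begin{proof}
This follows from the classical product formulas (see \cite[Section 2.1]{AM78}): for $t>0$ and $s=\sqrt{t/k}$, we have uniformly on $M$
\[
\varphi^t_{X+Y}=\lim_{k\to\infty}\big(\varphi_X^{t/k}\varphi_Y^{t/k}\big)^k,\qquad
\varphi^t_{[X,Y]}=\lim_{k\to\infty}\big(\varphi_Y^{-s}\varphi_X^{-s}\varphi_Y^{s}\varphi_X^{s}\big)^k.\qedhere
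\]
\end{proof}

Let $\pp$ be the Lie algebra of polynomial vector fields on $\R^n$ that preserve the standard form $\omega$. By the Poincar\'e lemma, these are the fields $X_\alpha$ with a polynomial potential $\alpha$. The next fact is classical as well.

\begin{lemma}\label{poly}
The Lie algebra $\pp$ is finitely generated.
\end{lemma}

\begin{proof}
Let $\pp_k\subset\pp$ be the space of fields whose coefficients are homogeneous of degree $k$, and let $E=\R^n$. In the symplectic case, $\pp_1=\mathfrak{sp}(E)$ and $\pp_k\simeq\operatorname{Sym}^{k+1}E^*$. In the volume preserving case, $\pp_1=\mathfrak{sl}(E)$ and $\pp_k$ is the kernel of the contraction $\operatorname{Sym}^kE^*\otimes E\to\operatorname{Sym}^{k-1}E^*$. In both cases $\pp_k$ is an irreducible $\pp_1$-module (see \cite{FH91}). The submodule $[\pp_2,\pp_k]\subset\pp_{k+1}$ contains the non-zero element $[x_2^2\partial_1,x_1^k\partial_2]$, so it equals $\pp_{k+1}$. Hence $\pp_0$, $\pp_1$ and $\pp_2$ generate $\pp$.
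\end{proof}

\section{Generating sets}

In Section \ref{smallsection} we construct generators of $G(M)$ with small support, each of which becomes a product of commutators once a fixed finite set is adjoined to it. In Section \ref{densesection} we show that $G(M)$ has a dense finitely generated subgroup.

\subsection{Generators with small support}\label{smallsection}

\begin{proposition}\label{generators}
Let $\U$ be an open cover of $M$. There exist a finite set $A\subset G(M)$ and a generating set $\HH$ of $G(M)$ such that every $h\in\HH$ has the following properties:
\begin{enumerate}
\item $h$ is the commutator of two elements of $G(U)$, for some $U\in\U$;
\item $h$ lies in the commutator subgroup of $\langle h,A\rangle$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $x\in M$. Choose a standard ball $V$ that contains $x$ and is contained in a member of $\U$. Choose points $x_0=x,x_1,\dots,x_4$ in $V$, no three of them collinear. We claim that for each permutation $\sigma$ of $\{0,1,2,3\}$ there is an element $g_\sigma\in G(V)$ that is the translation by $x_{\sigma(j)}-x_j$ near $x_j$, for $0\leq j\leq 3$. It suffices to treat a transposition $(j\,l)$. For this we apply Lemma \ref{move} three times, moving $x_j$ to $x_4$, then $x_l$ to $x_j$, and then $x_4$ to $x_l$, each time fixing a neighborhood of the remaining three points.

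Let $W$ be a ball around $x$, and let $W^j=W+x_j-x_0$ for $0\leq j\leq3$. We take $W$ so small that the closures of the $W^j$ are pairwise disjoint and contained in $V$, and that every $g_\sigma$ is a translation on every $W^j$. Each $f\in G(W)$ has four translated copies $f_0=f,f_1,f_2,f_3$, where $f_j$ is supported in $W^j$. They commute with each other and satisfy
\begin{equation}\label{permute}
g_\sigma f_jg_\sigma^{-1}=f_{\sigma(j)}.
\end{equation}

By compactness, finitely many of the balls $W$, say $W_1,\dots,W_r$, cover $M$. Let $A$ be the finite set of all the elements $g_\sigma$ associated with them. Choose $\eta>0$ smaller than the distance between $W_i^j$ and $W_i^l$ for all $i$ and all $j\neq l$. We call $f\in G(W_i)$ {\it small} if the support of each of its four copies has diameter less than $\eta$. Every point of $W_i$ has a neighborhood $U\subset W_i$ such that all elements of $G(U)$ are small. So, by Theorem \ref{TB}(2), the small elements generate $G(M)$. We define
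\[
\HH=\{f_0f_j^{-1}\mid 1\leq i\leq r,\ f\in G(W_i)\text{ small},\ 1\leq j\leq 3\}.
\]

Let $h=f_0f_j^{-1}\in\HH$. Choose $l\in\{1,2,3\}$ different from $j$, and let $a,b\in A$ correspond to the permutations $(0\,j)$ and $(0\,j\,l)$. Then $h=[f,a]$, which proves (1). By \eqref{permute},
\[
aha^{-1}=h^{-1}\quad\text{and}\quad h\cdot bhb^{-1}\cdot b^2hb^{-2}=f_0f_j^{-1}\cdot f_jf_l^{-1}\cdot f_lf_0^{-1}=1.
\]
So the order of $h$ in the abelianization of $\langle h,A\rangle$ divides both $2$ and $3$. This proves (2).

It remains to see that $\HH$ generates $G(M)$. Let $h\in\HH$ and let $e\in G(W_i)$ be small, for any $i$. The support of $h$ is the union of two sets of diameter less than $\eta$, and each of them meets at most one of the three balls $W_i^1,W_i^2,W_i^3$. Hence there is a $j\geq1$ such that $e_j$ commutes with $h$. Then
\[
ehe^{-1}=(e_0e_j^{-1})\,h\,(e_0e_j^{-1})^{-1}\in\langle\HH\rangle.
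\]
Since the small elements form a symmetric generating set of $G(M)$, the subgroup $\langle\HH\rangle$ is normal. It is not trivial, so it equals $G(M)$ by Theorem \ref{TB}(1).
\end{proof}

\subsection{Dense subgroups}\label{densesection}

\begin{lemma}\label{normalize}
Let $L\subset G(M)$ be a closed subgroup and $V$ a standard ball. Assume that every element of $\pp$ agrees on $V$ with an exact vector field on $M$ whose flow is contained in $L$. Then $G(V)$ normalizes the group $L_V$ of elements of $L$ with compact support in $V$.
\end{lemma}

\begin{proof}
Let $f\in L_V$ and $g\in G(V)$. The element $gfg^{-1}$ has compact support in $V$, so we only have to show that it lies in $L$.

First let $g$ be the time-one map of $X_\alpha$, where $\alpha$ has compact support in $V$. Approximate $\alpha$ in $C^1(\overline V)$ by polynomial potentials. By assumption, we obtain vector fields $X_k$ on $M$ that converge to $X_\alpha$ uniformly on $V$ and whose time-one maps $g_k$ belong to $L$. The trajectories of $X_\alpha$ starting in a compact subset of $V$ stay in a compact subset of $V$. By Gronwall's inequality, $g_k^{\pm1}\to g^{\pm1}$ uniformly on compact subsets of $V$. Let $K\subset V$ be a closed ball whose interior contains the supports of $\alpha$ and $f$. Then $g_kfg_k^{-1}\to gfg^{-1}$ uniformly on $K$, and for large $k$ both maps are the identity outside $K$. As $L$ is closed, $gfg^{-1}\in L$.

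Hence all products of such time-one maps normalize $L_V$. An arbitrary $g\in G(V)$ is a uniform limit of such products, as one sees by replacing the family $\alpha_t$ with a piecewise constant one. Using again that $L$ is closed, we get $gfg^{-1}\in L$.
\end{proof}

\begin{proposition}\label{dense}
There is a finite set $F\subset G(M)$ that generates a dense subgroup.
\end{proposition}

\begin{proof}
Cover $M$ by finitely many standard balls. For each ball $V$ of this cover, choose a non-trivial element $f_V\in G(V)$ and finitely many exact vector fields on $M$ whose restrictions to $V$ generate $\pp$. Such fields are obtained by cutting off the potentials of the generators given by Lemma \ref{poly}. Let $F$ consist of the elements $f_V$ and of the maps $\varphi_X^1$ and $\varphi_X^{\sqrt2}$, for all the chosen fields $X$. Let $L$ be the closure of $\langle F\rangle$.

Since $\Z+\sqrt2\,\Z$ is dense in $\R$, the group $L$ contains the flows of the chosen fields. By Lemma \ref{liealg}, the assumption of Lemma \ref{normalize} holds for every ball $V$ of the cover. So $L_V$ is normalized by $G(V)$. Since $L_V$ contains $f_V$ and $G(V)$ is transitive on $V$, every point $x\in V$ is moved by some element of $L_V$. This element displaces an open neighborhood $U_x\subset V$ of $x$. By Lemma \ref{displace}, the group $L$ contains all commutators of elements of $G(U_x)$. Proposition \ref{generators}(1), applied to the cover by the sets $U_x$, shows that $L=G(M)$.
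\end{proof}

\section{Proof of Theorem \ref{main} and Corollary \ref{cor}}

\begin{proof}[Proof of Theorem \ref{main}]
Let $E\subset G(M)$ be a finite set. Every point of $M$ has a neighborhood that is displaced by an element of $G(M)$. By compactness, there is an $\epsilon>0$ such that every subset of diameter at most $2\epsilon$ is displaced by an element of $G(M)$. Let $A$ and $\HH$ be given by Proposition \ref{generators} for a cover by open sets of diameter less than $\epsilon$, and let $F$ be given by Proposition \ref{dense}. Since $\HH$ generates $G(M)$, there are $h_1,\dots,h_k\in\HH$ such that
\[
\Gamma=\langle h_1,\dots,h_k\rangle\supset E\cup A\cup F.
\]
The group $\Gamma$ is dense because it contains $F$. It is perfect by Proposition \ref{generators}(2), because it contains $A$.

Let $N\subset\Gamma$ be a non-trivial normal subgroup. Its closure is normalized by the closure of $\Gamma$, which is the simple group $G(M)$. So $N$ is dense. We claim that $[h_i,h_j]\in N$ for all $i,j$. If $h_i$ and $h_j$ have disjoint supports, they commute. Otherwise, the union $K$ of their supports is a compact set of diameter at most $2\epsilon$. The elements displacing $K$ then form a non-empty open subset of $G(M)$, which has to meet $N$. So the claim follows from Lemma \ref{displace}.

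The quotient $\Gamma/N$ is thus abelian and perfect, hence trivial. This shows that $\Gamma$ is simple.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The group $\Gamma$ constructed above is dense in $G(M)$ and therefore infinite. Being simple, it has no non-trivial finite quotient. The image of a finite dimensional representation of $\Gamma$ is residually finite by Malcev's theorem, so it is trivial.
\end{proof}

\section{Groups of analytic diffeomorphisms}

This section contains the proof of Theorem \ref{analytic} and is independent of the previous ones. We first exhibit a ring of functions on $S^2\times S^2$ without invariant ideals of a certain kind. We then encode this ring in a group of diffeomorphisms, which gives an element that dies in every finite quotient. Finally we enlarge the group so that all its generators do.

\subsection{Reduction modulo $p$}
For a field $k$ let $S(k)=\{v\in k^3\mid v\cdot v=1\}$. For $v\in S(k)$ consider the linear map
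\[
\rho_v(x)=(v\cdot x)\,v+v\times x.
\]
A direct computation shows that $\rho_v\in\SO_3(k)$; over $\R$ it is the quarter turn about $v$. Up to sign, the off-diagonal entries of $\rho_v-\rho_v^T$ are the coordinates of $2v$.

Let $c_1,c_2\in\SO_3(\Z[1/5])$ be the rotations about the first and the second coordinate axis by the angle $\arccos(3/5)$. They have infinite order, so they generate a dense subgroup of $\SO_3(\R)$. This subgroup has more than $60$ elements, is not metabelian, and contains nine linearly independent matrices. Each of these properties is witnessed by the non-vanishing of finitely many rational numbers. We can therefore fix a positive multiple $N$ of $30$ such that the reduction of $\langle c_1,c_2\rangle$ modulo $p$ has the same three properties for all primes $p\nmid N$.

We need Dickson's classification (see \cite[Theorem 2.47]{DDT}): a finite subgroup of $\PGL_2(\Fp)$ is conjugate to a group of triangular matrices, or is dihedral, or is isomorphic to $\mathcal A_4$, $\mathcal S_4$ or $\mathcal A_5$, or is conjugate to $\PSL_2(\F_q)$ or $\PGL_2(\F_q)$ for a power $q$ of $p$. Recall also that $S(\F_q)$ has $q^2\pm q$ points if $q$ is odd.

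\begin{lemma}\label{orbits}
Let $p\nmid N$ and $v\in S(\Fp)$, and let $H_v\subset\SO_3(\Fp)$ be the finite group generated by $c_1$, $c_2$ and $\rho_v$. There is a power $q=q(v)$ of $p$ such that:
\begin{enumerate}
\item $v\in S(\F_q)$;
\item every orbit of $H_v$ in $S(\Fp)$ has at least $q(q-1)$ points;
\item $S(\F_q)$ is an orbit of $H_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Up to a change of basis, $\SO_3(\Fp)$ is the group $\PGL_2(\Fp)$ in its adjoint representation. As $H_v$ is not metabelian and has more than $60$ elements, it is conjugate to $\PSL_2(\F_q)$ or $\PGL_2(\F_q)$ for some $q$. In particular, the $\F_q$-span of $H_v$ in the space of $3\times3$-matrices has dimension at most $9$. By the choice of $N$, this span contains all matrices with entries in $\F_q$. So $H_v\subset\SO_3(\F_q)$, and (1) follows by considering $\rho_v-\rho_v^T$.

The stabilizer in $\SO_3(\Fp)$ of a point of $S(\Fp)$ is isomorphic to $\Fp^*$. Its stabilizer in the subgroup $\PSL_2(\F_q)$ of $H_v$ is therefore cyclic of order prime to $p$, hence of order at most $(q+1)/2$. Since $\PSL_2(\F_q)$ has order $q(q^2-1)/2$, we obtain (2). Finally, $S(\F_q)$ is invariant under $H_v$, and it is too small to contain two orbits because $q\geq7$.
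\end{proof}

Let $(v,w)$ be the coordinates on $B=S^2\times S^2$, and let $\Lambda$ be the set of the six transformations that send $(v,w)$ to
\[
(c_1v,w),\quad(c_2v,w),\quad(\rho_wv,w),\quad(v,c_1w),\quad(v,c_2w),\quad(v,\rho_vw).
\]
Let $R$ be the ring of functions on $B$ generated by $1/N$ and the six coordinates. For $a\in R$ and $g\in\Lambda$ we have $a\circ g\in R$. The function
\[
\phi=(2-v_3)(2-w_3)\in R
\]
satisfies $\phi\geq1$ on $B$. In positive characteristic, however, its zeros cannot be avoided:

\begin{proposition}\label{ideal}
Let $I\subset R$ be an ideal of finite index such that $I\circ g\subset I$ for all $g\in\Lambda$, and such that multiplication by $\phi$ is injective on $R/I$. Then $I=R$.
\end{proposition}

\begin{proof}
Assume that $I\neq R$. The finite ring $R/I$ then has a homomorphism to $\Fp$ for some prime $p\nmid N$. Evaluating all such homomorphisms on the coordinates, we get a non-empty finite set $\Sigma\subset S(\Fp)\times S(\Fp)$, which is mapped to itself by the reductions of the elements of $\Lambda$. Since $R/I$ is finite, $\phi$ is a unit in $R/I$, so $\phi$ has no zero on $\Sigma$.

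Let $q$ be the largest of the numbers $q(v)$ and $q(w)$ for $(v,w)\in\Sigma$. By symmetry we may assume that $q=q(v)$ for some $(v,w)\in\Sigma$. The set $\Sigma$ contains $\{v\}\times H_vw$. By Lemma \ref{orbits}(1) and the choice of $q$, every point of the orbit $H_vw$ lies in $S(\F_{q'})$ for some power $q'\leq q$ of $p$. The sets $S(\F_{q'})$ with $q'<q$ contain together at most
\[
\sum_{q'<q}2q'^2<\frac{2q^2}{p^2-1}<q(q-1)
\]
points. By Lemma \ref{orbits}(2), the orbit $H_vw$ therefore meets $S(\F_q)$, and by Lemma \ref{orbits}(3) it equals $S(\F_q)$. As $-3$ is a sum of two squares in $\F_q$, this orbit contains a point with third coordinate $2$. So $\phi$ has a zero on $\Sigma$, a contradiction.
\end{proof}

\subsection{Rotations by variable angles}
From now on, $M$ is a product of unit spheres of dimension at least $2$. For a factor $S^m$ of $M$, let $Z$ be the product of the other factors. An analytic map $\gamma\colon Z\to\SO_{m+1}(\R)$ defines an analytic diffeomorphism $(z,x)\mapsto(z,\gamma(z)x)$ of $M=Z\times S^m$, which preserves the volume by Fubini's theorem. The null-homotopic maps $\gamma$ form a group, which we call the {\it gauge group} of this factor. Let $\G$ be the group generated by the gauge groups of all the factors.

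\begin{lemma}\label{submersion}
Let $\Phi\colon Z\times\R^l\to\SO_{m+1}(\R)$ be an analytic map. Assume that for every $z\in Z$ we have $\Phi(z,0)=1$ and that the differential $D_z\colon\R^l\to\mathfrak{so}_{m+1}$ of $\Phi(z,\cdot)$ at $0$ is surjective. Then the gauge group is generated by the maps $z\mapsto\Phi(z,\xi(z))$, where $\xi\colon Z\to\R^l$ is analytic.
\end{lemma}

\begin{proof}
These maps are clearly null-homotopic. Let $D_z^*$ be the adjoint of $D_z$. The map $(z,X)\mapsto(z,\Phi(z,D_z^*X))$ is injective on the compact set $Z\times\{0\}$ and has invertible differential there. So it has an analytic inverse on $Z\times\Omega$, for some open neighborhood $\Omega$ of the identity. Hence every analytic map $Z\to\Omega$ is of the stated form.

Now let $\gamma$ be in the gauge group. A null-homotopy yields continuous maps $\gamma_0=1,\gamma_1,\dots,\gamma_k=\gamma$ such that each $\gamma_j\gamma_{j-1}^{-1}$ takes values in $\Omega$. We may take $\gamma_1,\dots,\gamma_{k-1}$ analytic: approximate each of them uniformly by a polynomial matrix $P$ and replace $P$ by $P(P^TP)^{-1/2}$. Thus $\gamma$ is a product of analytic maps $Z\to\Omega$.
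\end{proof}

For an analytic function $f\colon Z\to\R$, let $T(f)$ be the element of the gauge group that rotates the first two coordinates of $S^m$ by the angle $f$. Then $T(f+f')=T(f)T(f')$, and $g^{-1}T(f)g=T(f\circ g)$ for every analytic diffeomorphism $g$ of $Z$.

\begin{lemma}\label{normalgauge}
Let $y=(y_1,y_2,\dots)$ be the coordinates on one of the factors of $Z$. A normal subgroup of $\G$ that contains $T(y_1)$ contains the gauge group of $S^m$.
\end{lemma}

\begin{proof}
Conjugating by constant rotations of the two spheres involved, we see that the normal subgroup contains the rotation by the angle $y_k$ in any coordinate plane of $\R^{m+1}$, for every $k$. Denote these elements by $\gamma_1,\dots,\gamma_l$. For $X_1,\dots,X_l\in\mathfrak{so}_{m+1}$ set
\[
\Phi(z,X_1,\dots,X_l)=\prod_{j}[\exp X_j,\gamma_j(z)].
\]
The differential at $0$ is $\sum_j(1-\Ad\gamma_j(z))X_j$. Let $Y\in\mathfrak{so}_{m+1}$ be orthogonal to its image for the trace form. Then $Y$ commutes with all the $\gamma_j(z)$. At the point $z$, one of the angles $y_k$ satisfies $0<|y_k|\leq1$, so $Y$ preserves every coordinate plane. As $m+1\geq3$, the skew-symmetric matrix $Y$ is diagonal, hence zero. So Lemma \ref{submersion} applies, and the generators it provides lie in the normal subgroup.
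\end{proof}

\begin{lemma}\label{involutions}
There is a finite set $C\subset\G$ of involutions such that $\G$ is generated by the elements $\kappa$ that satisfy $\kappa^2=1$ and $(\kappa s)^3=1$ for some $s\in C$.
\end{lemma}

\begin{proof}
It is enough to treat the gauge group of one factor $S^m$. In $\SO_3(\R)\subset\SO_{m+1}(\R)$, let $s$ be the half turn about $(0,0,1)$, and let $k(\tau)$ be the half turn about $\frac12(\sqrt3\cos\tau,\sqrt3\sin\tau,1)$. The two axes form an angle of $\pi/3$, so $(k(\tau)s)^3=1$. The derivative $X$ of $k(\tau)k(0)$ at $\tau=0$ is a skew-symmetric matrix of rank $2$. Hence there are $b_1,\dots,b_l\in\SO_{m+1}(\R)$ such that the matrices $b_jXb_j^{-1}$ span $\mathfrak{so}_{m+1}$. We apply Lemma \ref{submersion} to
\[
\Phi(z,\tau_1,\dots,\tau_l)=\prod_jb_jk(\tau_j)k(0)b_j^{-1}.
\]
It shows that the gauge group is generated by the maps $z\mapsto b_jk(\tau(z))b_j^{-1}$ with $\tau\colon Z\to\R$ analytic. These satisfy the required relations with the constant involutions $b_jsb_j^{-1}$.
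\end{proof}

\subsection{Invisible elements}

\begin{definition}
An element $g\in\G$ is {\it invisible} if there exist a finitely generated group $P$, a homomorphism $P\to\G$, and a preimage of $g$ that is trivial in every finite quotient of $P$. It is {\it strongly invisible} if $P$ can be chosen finitely presented.
\end{definition}

By taking free products, one sees that a single group $P$ can be used for any finite set of invisible elements. It follows that the invisible elements form a normal subgroup of $\G$. The same holds for the strongly invisible elements.

In the next two lemmas we single out four distinct factors of $M$: two copies of $S^2$, whose product is $B$, a sphere with coordinates $y$, and the sphere $S^m$ on which the maps $T(f)$ act. Since $\pi_2(\SO_3(\R))=0$, the elements of $\Lambda$ belong to $\G$.

\begin{lemma}\label{invisible}
The element $T(y_1)$ is invisible.
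\end{lemma}

\begin{proof}
Let $f$ be one of the nine functions $1$, $1/N$, $1/\phi$, $v_j$, $w_j$ on $B$. It takes values in $[-1,1]$, so $u_f=\exp(i\arccos(f/2))$ is analytic, and $u_f+u_f^{-1}=f$. Let $U_0$ be the multiplicative group generated by the nine functions $u_f$. The ring $R_0$ spanned by $U_0$ over $\Z$ contains $R$ and $1/\phi$.

Put $\zeta=y_1+iy_2$. For $u\in U_0$, let $d(u)\in\G$ be the diffeomorphism that multiplies $\zeta$ by $u$ and fixes all other coordinates. For $a\in R_0$, let $t(a)=T(\re(a\zeta))$. The map $t$ is additive, and
\[
d(u)^{-1}t(a)d(u)=t(ua)\quad(a\in R_0),\qquad g^{-1}t(a)g=t(a\circ g)\quad(a\in R,\ g\in\Lambda).
\]
So the finitely generated group $P=\langle t(1),d(U_0),\Lambda\rangle$ contains $t(R_0)$.

Consider a finite quotient of $P$, and let $I_0$ be the set of all $a\in R_0$ such that $t(a)$ is trivial in this quotient. It is an additive subgroup of finite index, and it is an ideal by the first formula. By the second formula, $I=I_0\cap R$ satisfies $I\circ g\subset I$ for all $g\in\Lambda$. Since $\phi$ is invertible in $R_0$, multiplication by $\phi$ is injective on $R/I\subset R_0/I_0$. Proposition \ref{ideal} gives $1\in I$. Hence $t(1)=T(y_1)$ is trivial in the quotient.
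\end{proof}

This proof uses infinitely many relations, namely the commutativity of $t(R_0)$. With two more coordinates, a weaker form of commutativity follows from finitely many relations, and this turns out to be enough.

\begin{lemma}\label{stronglyinvisible}
If the sphere with coordinates $y$ has dimension at least $3$, then $T(y_1)$ is strongly invisible.
\end{lemma}

\begin{proof}
We write $x^g=g^{-1}xg$. Let $U$ be the finitely generated abelian group generated by $U_0$ and the groups $U_0\circ g$ for $g\in\Lambda$. Let $R_1$ be the ring of functions spanned by $U$. The kernel of the map from the group ring $\Z[U]$ onto $R_1$ is an ideal with a finite generating set $\mathcal B$, by Hilbert's basis theorem.

Put $\zeta_1=y_1+iy_2$, $\zeta_2=y_3+iy_4$ and $\zeta_\pm=\zeta_1\pm\zeta_2$. For $\nu\in\{1,2,+,-\}$ let $m_\nu=T(\re\zeta_\nu)$. For $u\in U$, let $d_1(u)\in\G$ multiply $\zeta_1$ by $u$ and fix $\zeta_2$, let $d_+(u)\in\G$ multiply $\zeta_+$ by $u$ and fix $\zeta_-$, and define $d_2(u)$ and $d_-(u)$ symmetrically. All other coordinates are fixed. The following statements hold in $\G$:
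\begin{enumerate}
\item[(a)] each $d_\nu$ is a homomorphism, and $d_1(u)d_2(u)=d_+(u)d_-(u)$;
\item[(b)] $\langle m_1,d_1(U)\rangle$ commutes with $\langle m_2,d_2(U)\rangle$;
\item[(c)] $m_\pm=m_1m_2^{\pm1}$, and $\langle m_+,d_+(U)\rangle$ commutes with $\langle m_-,d_-(U)\rangle$;
\item[(d)] $\prod_u\big(m_1^{d_1(u)}\big)^{n_u}=1$ for every $\sum_un_uu\in\mathcal B$, with the factors in some fixed order;
\item[(e)] $m_1^g=m_1$ and $d_1(u)^g=d_1(u\circ g)$ for $g\in\Lambda$ and $u\in U_0$.
\end{enumerate}
Together they amount to finitely many relations between the $m_\nu$, the elements of $\Lambda$, and the $d_\nu(u)$ with $u$ in a finite generating set of $U$. Let $P$ be the group with these generators and relations. It maps to $\G$. From now on we work in a finite quotient of $P$, keeping the same notation, and we show that $m_1=1$.

Let $L$ be the subgroup generated by the elements $m_1^{d_1(u)}$ for $u\in U$. By (a), (b) and (c), for all $u,u'\in U$ the two elements
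\[
m_1^{d_1(u)}m_2^{d_2(u)}=m_+^{d_+(u)}\quad\text{and}\quad m_1^{d_1(u')}\big(m_2^{d_2(u')}\big)^{-1}=m_-^{d_-(u')}
\]
commute. Using (b), we deduce that $[m_1^{d_1(u)},m_1^{d_1(u')}]$ lies in $\langle m_2,d_2(U)\rangle$, and therefore commutes with $m_1$ and $d_1(U)$. So the commutator subgroup $L'$ of $L$ is central in $\langle m_1,d_1(U)\rangle$. In particular, $L$ is nilpotent.

The finite group $L/L'$ is a $\Z[U]$-module generated by the class $\bar m$ of $m_1$. By (d), it is an $R_1$-module. Let $I=\{a\in R\mid a\bar m=0\}$. This is an ideal of finite index in $R$, and multiplication by $\phi$ is injective on $R/I$ because $1/\phi\in R_1$.

Let $a\in I$ and $g\in\Lambda$. Write $a=\sum_un_uu$ with $u\in U_0$, and put $\ell=\prod_u(m_1^{d_1(u)})^{n_u}$. Then $\ell\in L'$, so $\ell$ commutes with $d_1(\lambda)$, where $\lambda=e^{i\pi/3}\in U_0$ is the function $u_f$ for $f=1$. As $\lambda$ is constant, (e) shows that $g$ commutes with $d_1(\lambda)$. Hence $\ell^g$ commutes with $d_1(\lambda)$ too. By (e), the element $\ell^g$ belongs to $L$ and its class is $(a\circ g)\bar m$. Therefore
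\[
(\lambda-1)(a\circ g)\bar m=0.
\]
Since $\lambda-1=\lambda^2$ is a unit in $R_1$, we obtain $a\circ g\in I$.

Proposition \ref{ideal} now gives $I=R$, that is, $L=L'$. As $L$ is nilpotent, it is trivial.
\end{proof}

\subsection{Proof of Theorem \ref{analytic}}
Let $M=(S^2)^4$. Each factor can play the role of $S^m$ in Lemma \ref{invisible}. By Lemma \ref{normalgauge}, all elements of $\G$ are therefore invisible. If $M=(S^2)^3\times(S^3)^2$, then for each factor the remaining ones include two copies of $S^2$ and a copy of $S^3$. So in this case all elements of $\G$ are strongly invisible, by Lemma \ref{stronglyinvisible} and Lemma \ref{normalgauge}.

Let $C$ be the finite set from Lemma \ref{involutions}. There exist a group $P=\langle p_1,\dots,p_r\rangle$ and a homomorphism $\pi\colon P\to\G$ such that every $s\in C$ has a preimage $\tilde s$ that is trivial in all finite quotients of $P$. In the second case we take $P$ finitely presented. By Lemma \ref{involutions}, we can write each $\pi(p_i)$ as a word $W_i(\kappa_1,\dots,\kappa_l)$, where $\kappa_j\in\G$ and $\kappa_j^2=(\kappa_js_j)^3=1$ for some $s_j\in C$. Define
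\[
Q=\big\langle P,k_1,\dots,k_l\ \big|\ p_i=W_i(k_1,\dots,k_l),\ k_j^2=1,\ (k_j\tilde s_j)^3=1\big\rangle.
\]
This group is finitely generated, and it is finitely presented if $P$ is. Sending $k_j$ to $\kappa_j$ extends $\pi$ to a homomorphism $Q\to\G$.

In a finite quotient of $Q$, the elements $\tilde s_j$ are trivial. So $k_j^2=k_j^3=1$ there, hence all the $k_j$ are trivial, and then so are all the $p_i$. Thus $Q$ has no non-trivial finite quotient, and neither has its image $\Gamma\subset\G$. Since $\Gamma$ contains $C$, it is not trivial, and therefore it is infinite. This proves both parts of the theorem.
\qed

\end{document}
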